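# Truncated Formal Types, Character Degrees of $\mathrm{GL}_n$ over Local Rings, and a Conjecture of Onn

Claude

*Autonomous unpublished manuscript*

**Abstract.** Onn conjectured that the character degrees of $\mathrm{GL}_n$ over a finite quotient of a discrete valuation ring, and their multiplicities, are polynomials in the size of the residue field. We disprove this for every length $d\ge2$: the point count of any scheme of finite type over $\mathbb Z$ is a combination of such multiplicities. It follows that, for infinitely many $n$, no finite list of polynomial formulas describes the representations of $\mathrm{SL}_n(\mathbb Z_p)$. The same construction shows that Kac's polynomiality theorem fails for quivers with multiplicities.

## 1 Introduction

We begin by fixing the groups to be studied. Let

- $\mathbb F=\mathbb F_q$ be a finite field of characteristic $p$;
- $R_d=\mathbb F[[z]]/z^d\mathbb F[[z]]$ and $G_d(n)=\mathrm{GL}_n(R_d)$;
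- $r_D(G)$ be the number of irreducible complex characters of degree $D$ of a group $G$ (continuous ones if $G$ is profinite).

For $d=1$, Green [Gr] showed that the degrees and their multiplicities are polynomials in $q$. Onn [On, §1] conjectured that this persists for automorphism groups of finite modules over a discrete valuation ring. For $G_d(n)$ the conjecture predicts polynomials $N_\nu,D_\nu\in\mathbb Q[q]$, depending only on $n$ and $d$, such that
$$\sum_{\chi\in\operatorname{Irr}G_d(n)}T^{\chi(1)}=\sum_\nu N_\nu(q)\,T^{D_\nu(q)}.\tag{1.1}$$
This is known for $n=2$ [On], for $d=2$ and $n\le4$ [Si, PSS], and for $n=3$ and large $p$ [AKOV]. A weaker conjecture of Onn says that the left hand side depends on the valuation ring only through $q$. In that direction Singla [Si] settled length two, and Hadas [Ha] proved the following.

> For a smooth linear group scheme $\mathcal G$ of finite type over $\mathbb Z$, fixed $d$ and large $p$, the groups $\mathcal G(\mathbb Z/p^d)$ and $\mathcal G(\mathbb F_p[z]/z^d)$ have isomorphic complex group algebras.

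Our main result is that the dependence on $q$ is arbitrarily complicated.

**Theorem 1.1** (see Section 5.1). *Let $X$ be a scheme of finite type over $\mathbb Z$ and let $d\ge2$. For infinitely many odd $n$ there are finitely many $D_\nu\in\mathbb Z[q]$ and $c_\nu\in\mathbb Q(q)$ such that*
$$|X(\mathbb F_q)|=\sum_\nu c_\nu(q)\;r_{D_\nu(q)}\bigl(G_d(n)\bigr)$$
*whenever $p$ is large enough.*

**Theorem 1.2** (see Section 5.2). *The same statement holds for $\mathrm{SL}_n(\mathbb F_q[[z]])$, and for $\mathrm{SL}_n(\mathbb Z_p)$ with $q=p$, under the additional condition $\gcd(n,q-1)=1$.*

Take for $X$ a model of an elliptic curve without complex multiplication. If finitely many formulas of the shape (1.1) covered all primes, then $a_p=p+1-|X(\mathbb F_p)|$ would be given by finitely many rational functions of $p$. By Hasse's bound it would take finitely many values. But each value is taken on a set of primes of density zero [Se]. Hence **Onn's polynomiality conjecture is false for every $d\ge2$**, even if finitely many case distinctions are allowed. The same argument, applied to the primes $p\equiv2 \pmod n$, works for $\mathrm{SL}_n(\mathbb Z_p)$.

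Next let $\mathsf Q$ be a quiver, loops allowed, and give each vertex the multiplicity $d$. Let $a_{\mathsf Q,\mathbf v,d}(q)$ count the absolutely indecomposable representations of $\mathsf Q$ in free $R_d$-modules of ranks $\mathbf v$. It is a polynomial if $d=1$ [Ka] or if all ranks are at most one [HLR]. In the latter case Vernet [Ve] proved that its coefficients are non-negative, and both properties have been expected in general.

**Theorem 1.3** (see Section 5.3). *For each $d\ge3$ there are $\mathsf Q$ and $\mathbf v$, with all $v_i\le3$, such that $a_{\mathsf Q,\mathbf v,d}$ is not a polynomial in $q$.*

Our starting point is Yamakawa's treatment [Y] of the coadjoint orbits of $G_d(n)$, the truncated formal types of connections. His reflection functors come from shifting an orbit by a scalar and from writing it as $X(z-N)^{-1}Y$. The latter exchanges it with an orbit of the centralizer of $N$ [Y, Lemma 3.6 and §6.3], and is a local form of Harnad's duality [Hr]. We find the points and lines of an affine plane among the orbits of pole order three, and these two operations carry them to pole order two (Section 4). To pass from orbits to characters, we repeatedly separate an orbit into its restriction to the unipotent radical and a remainder (Section 3). The first step is the one underlying Boalch's shifting trick [Y, §5], and the iteration is a finite-field version of Duflo's method [Du].

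That length two contains the similarity problems of greater length is known [JP]. Encoding equations by incidences goes back to von Staudt and Mnëv [Mn], and the form of Theorem 1.1 is modelled on Belkale–Brosnan [BB]. Non-polynomial class numbers were found for pattern groups in [HP]. There the group can be designed to fit the variety, whereas here only $n$ and the degree are at our disposal. The main new step is to make a single degree record a whole configuration (Proposition 3.5).

Our $n$ is very large and not explicit. We make no claim about the total number of conjugacy classes of $G_d(n)$.

## 2 Preliminaries

This section collects notation and the facts needed from Green's theory. Throughout, $p>3$.

### 2.1 Truncated formal types

Put $O=\mathbb F[[z]]$ and $K=\mathbb F((z))$. The pairing $\operatorname{res}\operatorname{tr}$ identifies the dual of $M_v(R_d)$ with $z^{-d}M_v(O)/M_v(O)$. A $G_d(v)$-orbit in this space is called an *orbit of size $v$ and depth $d$*. We denote it by any representative $A\in M_v(K)$.

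Letting $x$ act by $z^dA$ makes $R_d^{\,v}$ an $R_d[x]$-module. Homomorphisms, direct sums and indecomposability of orbits refer to these modules. An orbit is *absolutely indecomposable* if its endomorphism algebra is local with residue field $\mathbb F$.

For $L\in M_m(K)$ let $\delta(L)=\dim_{\mathbb F}(LO^m+O^m)/O^m$. By the Smith normal form, this is the largest pole order of a minor of $L$. For orbits $A,A'$ of sizes $v,v'$ set
$$\rho(A,A')=\delta(\varphi\mapsto A'\varphi-\varphi A)=dvv'-\dim\operatorname{Hom}(A,A').\tag{2.1}$$
This number is independent of $d$, additive in each argument, and symmetric by the trace pairing. It is unchanged when the same scalar is added to $A$ and $A'$.

### 2.2 Characters of finite general linear groups

Write $H(\lambda)$ for the multiset of hook lengths of a partition $\lambda$. We use the following facts from [Gr] and [Ma, Chapter IV].

An irreducible character of $\mathrm{GL}_m(\mathbb F_{q^e})$ is given by attaching nonempty partitions $\lambda_c$ to distinct Frobenius orbits of multiplicative characters, of lengths $l_c$, with $\sum l_c|\lambda_c|=m$. Put $e_c=el_c$. If $S$ is a semisimple $\mathbb F$-algebra, then $\tau\in\operatorname{Irr}S^\times$ thus gives a family of pairs $(e_c,\lambda_c)$ for each simple factor. Its degree is a polynomial in $q$ determined by these data, and
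$$|S^\times|/\tau(1)=(\text{a power of }q)\cdot\prod_c\prod_{h\in H(\lambda_c)}(q^{e_ch}-1).\tag{2.2}$$
If all $e_c=1$, the partitions are attached to characters of $\mathbb F^\times$, and
$$2\deg_q\tau(1)=\dim S-\sum_{c,j}\lambda_{c,j}^2.\tag{2.3}$$

## 3 Reduced orbits and characters

In this section we express certain multiplicities $r_D(G_d(n))$ as numbers of tuples of small orbits.

### 3.1 Definition

Let $\mathcal A$ be a finite-dimensional $\mathbb F$-algebra with radical $J$, and let $\xi\in\mathcal A^*$. The identity $[ab,c]=[a,bc]+[b,ca]$ shows that
$$\mathcal A_\xi=\{a\mid\xi([a,\mathcal A])=0\}\quad\subset\quad\mathcal A'=\{a\mid \xi([a,J])=0\}$$
are subalgebras. Their unit groups are the stabilizers of $\xi$ and of $\xi|_J$. Put $S_\xi=\mathcal A_\xi/\operatorname{rad}\mathcal A_\xi$.

Repeating the construction with $\xi|_{\mathcal A'}$, and so on, gives a chain $\mathcal A\supset\mathcal A'\supset\mathcal A''\supset\cdots$. It stops at an algebra $\mathcal B\supset\mathcal A_\xi$ with $\xi([\mathcal B,\operatorname{rad}\mathcal B])=0$.

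**Definition 3.1.** The form $\xi$ is *reduced* if it vanishes on a Wedderburn complement of $\operatorname{rad}\mathcal B$ in $\mathcal B$.

The choice of complement is immaterial, since all complements are conjugate under $1+\operatorname{rad}\mathcal B$, which fixes $\xi|_{\mathcal B}$. Taking $\mathcal A=M_v(R_d)$, we may speak of reduced orbits. Adding a scalar to an orbit does not change the chain.

**Lemma 3.2.**

(i) *A direct sum of orbits is reduced if and only if every summand is.*

(ii) *If some term of the chain of an orbit $A$ is local with residue field $\mathbb F$, then $A$ is absolutely indecomposable. In this case it is reduced if and only if $\operatorname{res}\operatorname{tr}A=0$.*

*Proof.* (i) The projections $e_i$ onto the summands lie in $\mathcal A_\xi$, and $\xi(e_i\mathcal Ae_j)=0$ for $i\ne j$. As $\operatorname{rad}(e_i\mathcal Ae_i)=e_iJe_i$, we get $(e_i\mathcal Ae_i)'=e_i\mathcal A'e_i$. Hence the chain of the $i$-th summand ends at $e_i\mathcal Be_i$. Now use a complement containing all $e_i$.

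(ii) Both $\mathcal A_\xi$ and $\mathcal B$ are local with residue field $\mathbb F$, and the complement is $\mathbb F\cdot1$. ∎

### 3.2 Parametrization of characters

**Proposition 3.3.** *Suppose that $p$ is large compared with $\dim\mathcal A$. Then the characters $\chi\in\operatorname{Irr}\mathcal A^\times$ correspond bijectively to the pairs consisting of the $\mathcal A^\times$-orbit of a reduced form $\xi$ and a character $\tau\in\operatorname{Irr}S_\xi^\times$, in such a way that*
$$\frac{|\mathcal A^\times|}{\chi(1)}=q^{\frac12(\dim\mathcal A+\dim\mathcal A_\xi)-\dim S_\xi}\;\frac{|S_\xi^\times|}{\tau(1)}.\tag{3.1}$$

*Proof.* We use the orbit method for $U=1+J=\exp J$ [Kz]. The irreducible characters $\theta_\eta$ of $U$ correspond to the $U$-orbits of forms $\eta\in J^*$, by
$$\theta_\eta(\exp x)=|U\eta|^{-1/2}\sum_{\eta'\in U\eta}\psi(\eta'(x)),$$
where $\psi$ is a fixed nontrivial additive character of $\mathbb F$. Moreover $\theta_\eta$ is induced from $\psi\circ\eta\circ\log$ on $\exp\mathfrak p$, for any polarization $\mathfrak p$ of $\eta$.

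We argue by induction on $\dim\mathcal A$, adding the assertion that $\chi$ lies over $\theta_{\xi|_J}$. Fix $\eta$ in each $\mathcal A^\times$-orbit of $J^*$. It determines $\mathcal A'$.

If $\mathcal A'=\mathcal A$, then $\eta$ has exactly one reduced extension $\xi$, and $\mathcal A_\xi=\mathcal A$. The character $\theta_\eta$ is linear and invariant, so it extends to $\mathcal A^\times=S_\xi^\times\ltimes U$. The characters over it are the products of this extension with the $\tau$'s, and (3.1) holds.

Assume now $\mathcal A'\ne\mathcal A$. Put $J'=J\cap\mathcal A'$ and $U'=1+J'$. Let $\kappa$ be the $\mathcal A'^\times$-invariant linear character $\psi\circ\eta\circ\log$ of $U'$.

*Orbits.* Restriction $\xi\mapsto\xi'=\xi|_{\mathcal A'}$ maps the extensions of $\eta$ onto the extensions of $\eta|_{J'}$. Its fibres are cosets of $(\mathcal A'+J)^\perp$. By the definition of $\mathcal A'$, the map $x\mapsto\eta([x,\cdot\,])$ sends $J$ onto $\mathcal A'^\perp$, and hence $J'$ onto $(\mathcal A'+J)^\perp$. For $u=1+x\in U'$ we have
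$$\xi(uau^{-1})-\xi(a)=\xi([x,au^{-1}])=\eta([x,a]).$$
So $U'$ is transitive on each fibre. Therefore the $\mathcal A^\times$-orbits over the orbit of $\eta$ correspond to the $\mathcal A'^\times$-orbits of extensions of $\eta|_{J'}$. This correspondence preserves reducedness.

The same surjectivity shows that $\mathcal A'_{\xi'}=\mathcal A_\xi+J'$, and that $\mathcal A_\xi$ has codimension $\dim\mathcal A/(\mathcal A'+J)$ in it. Hence $S_{\xi'}=S_\xi$ and
$$\dim\mathcal A+\dim\mathcal A_\xi=\dim\mathcal A'+\dim\mathcal A'_{\xi'}+\dim J/J'.\tag{3.2}$$

*Characters.* The inertia group of $\theta_\eta$ is $\mathcal A'^\times U$. We claim that $\theta_\eta$ and $\kappa$ have the same obstruction class in $H^2(\mathcal A'^\times/U',\mathbb C^\times)$. It suffices to check this on Sylow subgroups. For primes other than $p$ both classes vanish by coprimality [Is, Corollary 8.16].

A Sylow $p$-subgroup of $\mathcal A'^\times$ is $1+\mathfrak u$, with $\mathfrak u\supset J'$ a nilpotent subalgebra. Choose in $J$ a complete flag of ideals of $\mathfrak u+J$. Its Vergne polarization $\mathfrak p$ contains $J'$ and is stable under $1+\mathfrak u$. Thus $1+\mathfrak u$ acts on the induced model of $\theta_\eta$ by $(\omega(u)\phi)(g)=\phi(u^{-1}gu)$, and $\omega(u)=\kappa(u)^{-1}\theta_\eta(u)$ for $u\in U'$. If $\tilde\kappa$ is a projective extension of $\kappa$, then $ug\mapsto\tilde\kappa(u)\omega(u)\theta_\eta(g)$ is a projective extension of $\theta_\eta$ with the same factor set. This proves the claim.

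Clifford theory [Is, Chapters 6 and 11] now gives a bijection between the characters $\chi$ of $\mathcal A^\times$ over $\theta_\eta$ and the characters $\chi'$ of $\mathcal A'^\times$ over $\kappa$. Since $\theta_\eta(1)=|J/J'|^{1/2}$, it satisfies
$$|\mathcal A^\times|/\chi(1)=|J/J'|^{1/2}\,|\mathcal A'^\times|/\chi'(1).$$
Apply the induction hypothesis to $\mathcal A'$. By the character formula for $1+\operatorname{rad}\mathcal A'$, the character attached to $(\xi',\tau)$ lies over $\kappa$ exactly when $\xi'|_{J'}=\eta|_{J'}$. Together with (3.2), this completes the induction. ∎

### 3.3 Separation by the degree

Let $I=\{1,\dots,s\}$ and $\mathbf v\in\mathbb Z_{>0}^I$, with some $v_i$ odd. Fix

- algebraically independent real numbers $1<\mu_1<\dots<\mu_s<3/2$;
- a number $0<\varepsilon<1/2$ smaller than all $\mu_{i+1}-\mu_i$;
- an odd integer $k$ larger than $2\varepsilon^{-1}\sum v_i$, and hence larger than every $2v_i+1$.

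For $N\to\infty$ choose integers $m_i=\mu_iN+O(1)$ such that $n=k\sum v_im_i$ is odd. Let $(m^k)$ denote the rectangle with $k$ rows of length $m$, and put $\mathcal H=\bigsqcup_iH((m_i^k))$. The next lemma is proved in Appendix A.

**Lemma 3.4.** *Let $N$ be large. Suppose that positive integers $w_c,e_c$ and nonempty partitions $\lambda_c$ satisfy*
$$\bigsqcup_c e_cH(\lambda_c)=\mathcal H,\qquad\sum_cw_ce_c|\lambda_c|=n.$$
*Then, up to order and transposition of the partitions, the triples $(w_c,e_c,\lambda_c)$ are $(v_i,1,(m_i^k))$, $i\in I$.*

Let $\mathcal P_d(v)$ be the set of reduced, absolutely indecomposable orbits of size $v$ and depth $d$. Write $[\,\cdot\,]$ for the truth value of a statement. The *pattern* and the *weight* of a tuple $\mathbf A\in\prod_i\mathcal P_d(v_i)$ are
$$\pi_{ij}=\rho(A_i,A_j)+[A_i\simeq A_j],\qquad W(\mathbf A)=\prod_i\bigl(q-1-\#\{j<i\mid A_j\simeq A_i\}\bigr).$$

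**Proposition 3.5.** *Let $\Pi$ be a finite set of symmetric $I\times I$ integer matrices with odd diagonal entries, and let $N$ be large. There are $D_\pi\in\mathbb Z[q^{\pm1}]$, $\pi\in\Pi$, such that for every $d$, and for $p$ large compared with $n$ and $d$,*
$$r_{D_\pi(q)}(G_d(n))=\sum_{\mathbf A\text{ of pattern }\pi}W(\mathbf A).$$

*Proof.* Define
$$D_\pi=q^{a}\prod_{h=1}^n(q^h-1)\Big/\prod_{h\in\mathcal H}(q^h-1),\tag{3.3}$$
where $a\in\mathbb Z$ is fixed by $2\deg D_\pi=k^2\sum_{i,j}\pi_{ij}m_im_j-k\sum_i m_i^2$.

Let $\chi$ correspond to $(A,\tau)$ under Proposition 3.3. By (2.2) and (3.1), $\chi(1)$ is the value of a function of the shape (3.3), with $\bigsqcup e_cH(\lambda_c)$ in place of $\mathcal H$. This function has degree $\frac12\rho(A,A)+\deg_q\tau(1)$. Only finitely many such functions occur for given $n$ and $d$, and a product $\prod(q^h-1)$ determines its multiset of exponents. So for large $q$, we have $\chi(1)=D_\pi(q)$ if and only if the multisets and the degrees agree.

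The simple factors of $S_\xi$ correspond to the indecomposable summands of $A$. If the endomorphism algebra of a summand has residue field $\mathbb F_{q^e}$, then this field acts on the summand, whose size is therefore $ew$ for an integer $w$. Thus $n=\sum w_ce_c|\lambda_c|$.

By Lemmas 3.4 and 3.2(i), the multiset equals $\mathcal H$ exactly in the following situation. We have $A=\bigoplus_iA_i^{\oplus km_i}$ with $A_i\in\mathcal P_d(v_i)$, and for each $i$ the character $\tau$ attaches $(m_i^k)$ or its transpose to a character of $\mathbb F^\times$. These characters must be distinct for isomorphic $A_i$, so they can be chosen in $W(\mathbf A)$ ways.

Let $\pi'$ be the pattern of $\mathbf A$. By (2.3), twice the degree is
$$k^2\sum_{i,j}\pi'_{ij}m_im_j-\sum_i b_i,$$
where $b_i=km_i^2$ for $(m_i^k)$ and $b_i=k^2m_i$ for its transpose. Suppose that this equals $2\deg D_\pi$. Since $\pi'_{ij}\ge0$, the matrix $\pi'$ is bounded independently of $N$ and $d$. The numbers $\mu_i\mu_j$, $i\le j$, are linearly independent over $\mathbb Q$, so for large $N$ we may compare the coefficients of $m_im_j$. Reducing the coefficient of $m_i^2$ modulo $k^2$ shows that no partition is transposed, and then $\pi'=\pi$. The converse is clear. ∎

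If $a<0$ in (3.3), then $D_\pi(q)$ is never an integer and the multiplicity is zero. Such $D_\pi$ may be discarded, and the others lie in $\mathbb Z[q]$.

## 4 Points and lines

In this section we recover plane incidence geometry from the numbers $\rho$.

### 4.1 Orbits of size two and three

**Definition 4.1.** A *frame* is a triple $\zeta_0,\zeta_1,\zeta_2\in K/O$ whose pairwise differences have pole order two. An orbit $A$ of size $v\in\{2,3\}$ is *admissible* for the frame if
$$\rho(A,A)=3v(v-1),\qquad\rho(\zeta_\sigma,A)\le2v\quad(\sigma=0,1,2).$$

Let $C(f)$ be the companion matrix of a monic polynomial $f\in R_3[x]$. We call $\zeta_0+z^{-3}C(f)$ a *line* and $\zeta_0+z^{-3}C(g)$ a *point* if
$$f=x^2+(az+cz^2)x+bz^2,\qquad g=x^3+(a'z+c'z^2)x^2+b'z^2x,$$
with $a,b,c,a',b',c'\in\mathbb F$. To them we attach the line in $\mathbb F^2$ with slope $a$ and intercept $b-a^2$, and the point $(a',b')\in\mathbb F^2$.

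**Lemma 4.2.**

(i) *All lines and points are admissible. For a line and a point, $\rho=12$ if they are incident in $\mathbb F^2$, and $\rho=13$ otherwise.*

(ii) *Every admissible orbit of size two is a line.*

(iii) *Let $A$ be admissible of size three and not a point. Then $A-\zeta_0$ has pole order four and nilpotent leading coefficient. For a line $A'$, the condition $\rho(A,A')=12$ depends only on $(a,b)$, and it holds for exactly $q-1$ or $2q-1$ pairs $(a,b)$.*

*Proof.* By a scalar shift we may assume $\zeta_0=0$.

(i) Over $R_3$ we have $\dim\operatorname{Hom}(C(f_1),C(f_2))=\dim R_3[x]/(f_1,f_2)$ for all monic $f_1,f_2$. Admissibility follows from this and (2.1). The remainder of $g$ modulo $f$ is $(b'-aa'-b+a^2)z^2x$, and $z^2x$ spans the socle of $R_3[x]/(f)$. Hence $\dim\operatorname{Hom}$ is $6$ in the incident case and $5$ otherwise.

For the other parts let $A$ be admissible of size $v$. The monic polynomial $\det(y-z^2A)$ takes values in $O$ at the three elements $z^2\zeta_\sigma$, which are distinct modulo $z$. By interpolation,
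$$\text{the characteristic polynomial of }z^2A\text{ lies in }O[y].\tag{4.1}$$
Let $j$ be the pole order of the traceless part of $A$.

(ii) Here $\rho(A,A)=2j$, so $j=3$. By (4.1), $z^3A$ is integral and non-scalar modulo $z$. It is therefore conjugate to a companion matrix, and (4.1) gives the required form of $f$.

(iii) The operator $\operatorname{ad}A$ is alternating for the trace form and has rank at most six. Its leading coefficient has rank at least four. So its first six Smith exponents are $-j$ four times and $m-j$ twice, for some $0\le m\le\infty$. The equation $18=4j+2\max(0,j-m)$ leaves $(j,m)=(3,0)$ or $(4,3)$. In the first case $z^3A$ is cyclic, and $A$ is a point by (4.1).

In the second case $M=z^4A$ is integral, and modulo $z$ it is nilpotent of type $(2,1)$. By successive approximation we conjugate it into the transversal slice
$$M=\begin{pmatrix}\alpha&1&0\\ \beta&\alpha&u\\ w&0&\gamma\end{pmatrix},\qquad\alpha,\beta,\gamma,u,w\in zO.$$
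As $\delta(A)\le6$, the $2\times2$ minors of $M$ lie in $z^2O$. Thus $\gamma,u,w\in z^2O$. By (4.1), $2\alpha+\gamma\in z^2O$ and $\alpha^2-\beta+2\alpha\gamma\in z^4O$. Hence $\alpha\in z^2O$ and $\beta\in z^4O$.

The form $\operatorname{tr}(M[\cdot,\cdot])$ is unimodular on a complement of the centralizer $\mathfrak c$ of $E_{12}$. Since $M\equiv E_{12}\pmod{z^2}$, its Schur complement agrees modulo $z^4$ with its restriction to $\mathfrak c$. Now $[\mathfrak c,\mathfrak c]$ is spanned by $E_{12},E_{13},E_{32}$, which pair with $M$ to give $\beta,w,u$. So $m=3$ means that $u\equiv u_0z^3$ and $w\equiv w_0z^3$ modulo $z^4$, with $(u_0,w_0)\ne(0,0)$. Let $\alpha_0,\gamma_0$ be the coefficients of $z^2$ in $\alpha,\gamma$.

At depth four a line is given by the matrix $M'=zC(f)$, where $C(f)\equiv E_{21}\pmod z$. In the equation $M'\varphi=\varphi M$, eliminate the first column of $\varphi$. The other two columns $y,y'\in R_4^2$ must satisfy
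$$(M'-\alpha)^2y=wy',\qquad(M'-\gamma)y'=uy.$$
Here $(M'-\alpha)^2=-z^3(a+2\alpha_0)E_{21}$. The second row of the second equation expresses $zy'_1$ as an element of $z^2R_4$ depending on $y_2$ and $y_2'$. This imposes three linear conditions over $\mathbb F$. After substitution, the remaining rows say that $(y_1,y'_2)\bmod z$ is killed by
$$\begin{pmatrix}a+2\alpha_0&w_0\\u_0&b+a\gamma_0+\gamma_0^2\end{pmatrix}.$$
If $r\in\{1,2\}$ is the rank of this matrix, then $\rho(A,A')=24-(16-3-r)=11+r$. Thus $\rho=12$ exactly when
$$(a+2\alpha_0)(b+a\gamma_0+\gamma_0^2)=u_0w_0.$$
This has $q-1$ solutions if $u_0w_0\ne0$, and $2q-1$ otherwise. ∎

A point, by contrast, is incident with exactly $q$ pairs $(a,b)$. This will let us remove the orbits in (iii).

**Lemma 4.3.** *Let $d\ge3$ and let $\zeta_0$ have depth $d$ and no residue. All lines and points are absolutely indecomposable, and they lie in $\mathcal P_d$ exactly when $c=0$, respectively $c'=0$. Two distinct such orbits of the same size satisfy $\rho(A,A')\ge\rho(A,A)+2$.*

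*Proof.* Modulo $z$, every element of $\mathcal A'$ commutes with a regular nilpotent matrix. So $\mathcal A'$ is local with residue field $\mathbb F$, and Lemma 3.2(ii) applies. For the last assertion, the difference of the two polynomials is not a multiple of the socle element $z^2x^{v-1}$. It therefore generates an ideal of dimension at least two. ∎

### 4.2 Harnad duality

To reach depth two we exchange the roles of the two variables. Write $R_2=\mathbb F[t]/t^2$ and $\Lambda=R_2[[z]]$. An orbit of depth two with nilpotent leading coefficient is then a $\Lambda$-module which is free of finite rank over $R_2$.

For $A\in\mathrm{GL}_v(K)$ with $P=A^{-1}\in M_v(O)$, define
$$A^\vee=\Lambda^v/(P-t)\Lambda^v\simeq O^v/P^2O^v.$$
This is an orbit of depth two and size $\operatorname{ord}\det P$. It is the duality of [Y, Lemma 3.6] in module form, and we prove over $\mathbb F$ the properties that we need.

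**Lemma 4.4.**

(i) *Let $M$ be an orbit of depth two with nilpotent leading coefficient. If $\dim\operatorname{Hom}(0,M)=v$, where $0$ is the zero orbit of size one, then $M\simeq A^\vee$ for some $A$ of size $v$.*

(ii) *We have $\dim\operatorname{Hom}(A^\vee,A'^\vee)=v\operatorname{ord}\det P'+v'\operatorname{ord}\det P-\rho(A,A')$.*

(iii) *Consider the matrices $A=z^{-3}L$, where $L\in\mathrm{GL}_v(O)$ is a single Jordan block modulo $z$. Two of them have isomorphic duals if and only if they define the same orbit. Each such $A^\vee$ satisfies the hypothesis of Lemma 3.2(ii), and it is reduced if and only if $\operatorname{res}\operatorname{tr}A=0$.*

*Proof.* (i) The module $M$ has a square presentation matrix over $\Lambda$, namely its characteristic matrix. Removing unit entries gives one of the form $Q_0+tQ_1$, of some size $g$, with $Q_0\equiv0\pmod z$. Then $v=\dim M/zM=2g-\operatorname{rank}Q_1(0)$, so $Q_1(0)$ has corank $v-g$. The $v\times v$ matrix
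$$\begin{pmatrix}Q_0+tQ_1&tU\\tV&1\end{pmatrix}$$
presents the same module. For suitable constant $U,V$ its coefficient of $t$ is invertible, and it is then equivalent to a matrix $P-t$.

(ii) Let $\mathcal L=M_{v'\times v}(O)$. The Hom space is the kernel of $\varphi\mapsto\varphi P-P'\varphi$ on $\mathcal L/P'^2\mathcal L$, so it has the same dimension as the cokernel. Multiplying by $A'$ on the left and by $A$ on the right turns the cokernel into
$$A'\mathcal LA/(P'\mathcal LA+\mathcal I),\qquad\mathcal I=\{A'\varphi-\varphi A\mid\varphi\in\mathcal L\}.$$
Since $\varphi-P'\varphi A\in\mathcal I$, the denominator equals $\mathcal L+\mathcal I$. The formula follows by comparing both lattices with $\mathcal L$.

(iii) The matrix $z^3-tL$ is a minimal presentation of $A^\vee$. An isomorphism of duals amounts to an identity $g(z^3-tL)=(z^3-tL')h$ with $g,h\in\mathrm{GL}_v(\Lambda)$. Comparing coefficients of $t$, such $g,h$ exist exactly when $L$ and $L'$ are conjugate modulo $z^3$.

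As a matrix on $R_3^{\,v}\otimes_{\mathbb F}R_2$, the dual is $Z+tB$. Here $Z$ is multiplication by $z$, and $B(y_0+y_1z+y_2z^2)=Ly_2$. The centralizer of $Z$ is $M_v(R_3)$, on which $\operatorname{tr}(Bb)=\operatorname{res}\operatorname{tr}(Ab)$. Hence the second term of the chain of $A^\vee$ is $M_v(R_3)+tM_{3v}(\mathbb F)$, and the third is $M_v(R_3)'+tM_{3v}(\mathbb F)$. The latter is local with residue field $\mathbb F$, as in Lemma 4.3. Finally $\operatorname{tr}B=\operatorname{res}\operatorname{tr}A$. ∎

### 4.3 Equations as incidences

**Lemma 4.5.** *For a scheme $X$ of finite type over $\mathbb Z$ there are finite sets $I_2,I_3$ and a function $\Phi\colon\{0,1\}^{I_2\times I_3}\to\mathbb Q(q)$ such that*
$$|X(\mathbb F_q)|=\sum\Phi(\text{incidence matrix}).$$
*The sum runs over all families of non-vertical lines indexed by $I_2$ and points indexed by $I_3$ in $\mathbb F_q^2$.*

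*Proof.* Replacing $X$ by a disjoint union of affine strata, we may assume that it is affine. After adding variables, all its equations have the form $y_4=y_1y_2+y_3$, where each $y_i$ is a variable, $0$ or $1$.

For the moment allow, besides incidence, the relations "same slope" and "same abscissa" and their negations. Choose points $P_0,P_1$ of different abscissae on a line $\ell_0$, and a line $\ell_1\ni P_0$ of different slope. There are $q^3(q-1)^2$ choices. Each gives unique affine coordinates, with the same vertical direction, in which $P_0=(0,0)$, $P_1=(1,0)$ and $\ell_1$ is the diagonal.

Represent a variable $y$ by the point $(y,0)$. The allowed relations determine uniquely, in turn:

- the point $(y,y)$, and the horizontal line of height $y$;
- any point $(y',y)$;
- the line of slope $y_1$ through $P_0$ and $(1,y_1)$;
- its parallel through $(0,y_3)$.

The equation says that $(y_2,y_4)$ lies on this last line. So the resulting system of relations has $q^3(q-1)^2|X(\mathbb F_q)|$ solutions.

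It remains to remove the extra relations. If two lines have $\nu$ common points, then $\nu\in\{0,1,q\}$, and $\nu(q-\nu)/(q-1)$ is the indicator of their slopes being different. This expression and its complement are sums, over two new points, of functions of the incidences. Abscissae are treated dually, using two new lines. ∎

## 5 Proofs of the main theorems

### 5.1 Proof of Theorem 1.1

First let $d\ge3$. Take $I_2,I_3,\Phi$ from Lemma 4.5. Let the index set $I$ consist of

- three indices of size $v_i=1$;
- the set $I_2$, with $v_i=2$, and the set $I_3$, with $v_i=3$;
- two further indices $j',j''$ of size two for each $j\in I_3$.

Consider tuples $\mathbf A\in\prod\mathcal P_d(v_i)$ whose members of size one form a frame and whose other members are admissible for it. These are conditions on the pattern. By Lemma 4.2 they force all entries of the pattern to be at most $37$. So they define a finite set $\Pi$ of patterns, independent of $d$, with diagonal entries $1$, $7$ and $19$. The number of reduced frames is $F_d=q^{d-1}(q-1)(q-2)$.

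For $\pi\in\Pi$ put $\iota_{ij}=[\pi_{ij}=12]$ and
$$W_\pi=\prod_i\bigl(q-1-\#\{j<i\mid v_j=v_i,\ \pi_{ij}=\pi_{ii}\}\bigr),$$
$$\Psi_j=\frac1{1-q}\Bigl(\iota_{j'j}-\frac{q-1}{q^2}\Bigr)\Bigl(\iota_{j''j}-\frac{2q-1}{q^2}\Bigr),\qquad c_\pi=\frac{\Phi(\iota|_{I_2\times I_3})}{F_dW_\pi}\prod_{j\in I_3}\Psi_j.$$
By Proposition 3.5,
$$\sum_{\pi\in\Pi}c_\pi\,r_{D_\pi(q)}(G_d(n))=\frac1{F_d}\sum_{\mathbf A}\frac{W(\mathbf A)}{W_\pi}\,\Phi\prod_{j\in I_3}\Psi_j.\tag{5.1}$$
By Lemmas 4.2(ii) and 4.3, the ratio $W(\mathbf A)/W_\pi$ depends only on the members of size three. It equals $1$ when they are all points.

Sum first over $A_{j'}$ and $A_{j''}$, each of which runs through the $q^2$ reduced lines. If $\nu$ of these lines satisfy $\rho(\cdot,A_j)=12$, the sum of $\Psi_j$ is
$$\frac{(\nu-q+1)(\nu-2q+1)}{1-q}.$$
By Lemma 4.2, this is $1$ if $A_j$ is a point and $0$ otherwise. For each frame, what remains of (5.1) is the sum in Lemma 4.5. Hence (5.1) equals $|X(\mathbb F_q)|$. Letting $N$ grow gives infinitely many $n$.

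Now let $d=2$. Use tuples consisting of orbits $M_i\in\mathcal P_2(3v_i)$, $i\in I$, and one more orbit $E\in\mathcal P_2(1)$. Impose on the pattern the conditions $\rho(E,M_i)=5v_i$, that is, $\dim\operatorname{Hom}(E,M_i)=v_i$.

Shift all members by the residue-free scalar $-E$. Each $M_i$ is indecomposable and has a nonzero homomorphism from the zero orbit, so its leading coefficient is nilpotent. By Lemma 4.4(i) and (ii), $M_i\simeq A_i^\vee$ with $A_i$ of size $v_i$, and
$$\rho(M_i,M_j)=12v_iv_j+\rho(A_i,A_j).$$
Require the matrix $(\pi_{ij}-12v_iv_j)$ to lie in $\Pi$. The three scalars $A_i$ then form a frame. They have pole order three, since their duals have size three. So all lines and points of this frame are of the form in Lemma 4.4(iii). Their duals are pairwise distinct, and they lie in $\mathcal P_2$ exactly when $c=0$, respectively $c'=0$.

The preceding computation therefore applies to the matrices $(\pi_{ij}-12v_iv_j)$. The only changes are an extra factor $q-1$ in the weights, coming from $E$, and the number of pairs of $E$ and a frame, which is $F_2=q^2(q-1)^2(q-2)$. ∎

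### 5.2 Proof of Theorem 1.2

In Section 5.1, neither $n$ nor the $D_\pi$ depend on $d\ge3$. Assume $\gcd(n,q(q-1))=1$. Then $G_d(n)=R_d^\times\times\mathrm{SL}_n(R_d)$, so
$$r_D(G_d(n))=(q-1)q^{d-1}\,r_D(\mathrm{SL}_n(R_d)).$$

Consider an irreducible representation of $\mathrm{SL}_n(O)$ which factors through $R_e$ but not through $R_{e-1}$, where $e\ge2$. Put $l=\lfloor e/2\rfloor$. Its restriction to the abelian congruence subgroup $\mathfrak{sl}_n(R_l)$ of $\mathrm{SL}_n(R_e)$ contains a character given by a matrix $M$ over $R_l$ which is non-scalar modulo $z$. The conjugacy class of $M$ has at least $|[M,zM_n(R_l)]|\ge q^{l-1}$ elements. So the degree of the representation is at least $q^{l-1}$.

Hence there is a single $d$ such that, for large $q$, all representations of the degrees $D_\pi(q)$ factor through $R_d$. Theorem 1.1 for this $d$ gives the assertion for $\mathrm{SL}_n(O)$. The same bound holds over $\mathbb Z_p$, and the theorem of Hadas quoted in the introduction transfers the identity to $\mathrm{SL}_n(\mathbb Z_p)$. ∎

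### 5.3 Proof of Theorem 1.3

Suppose that $a_{\mathsf Q,\mathbf v,d}$ is a polynomial for all $\mathsf Q$ and all $\mathbf v$ with entries at most three. By the Krull–Schmidt theorem and Galois descent, as in [Ka], the number of all isomorphism classes of rank $\mathbf v$ is then a polynomial as well.

Take $I$ and $\mathbf v$ as in Section 5.1, and let $\mathsf Q$ have $n_{ij}$ arrows from $i$ to $j$ for $i\le j$. By Burnside's lemma, that number is
$$\sum_{(M_i)}\ \prod_i|\operatorname{Aut}M_i|^{-1}\ \prod_{i\le j}q^{\,n_{ij}\dim\operatorname{Hom}(M_i,M_j)},$$
where $M_i$ runs through the conjugacy classes of $G_d(v_i)$. Vary the $n_{ij}$ and invert Vandermonde matrices. This shows that the sum of $\prod_i|\operatorname{Aut}M_i|^{-1}$ over the tuples with any prescribed values of $\rho(z^{-d}M_i,z^{-d}M_j)$ is a rational function of $q$.

Now repeat the computation (5.1) with these sums, using $\rho$ for the pattern and omitting $W$ and $W_\pi$. By Lemma 4.2, all members of an admissible tuple have the same single eigenvalue modulo $z$. So invertibility restricts only $\zeta_0$, and the weighted number of frames is a nonzero rational function. Each line or point of $\mathbb F^2$ is represented by $q$ orbits. Each of these has $(q-1)q^{h-1}$ automorphisms, where $h=dv^2-3v(v-1)$.

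The factors $\Psi_j$ again remove the orbits of Lemma 4.2(iii). We obtain $|X(\mathbb F_q)|$ multiplied by a fixed nonzero rational function. Thus $|X(\mathbb F_q)|$ would be a rational function of $q$ for every $X$ and all $p>3$. This fails for $X=\operatorname{Spec}\mathbb Z[y]/(y^2+1)$. ∎

## A Appendix on hook lengths

Here we prove Lemma 3.4. Suppose that it fails along a sequence $N\to\infty$; we pass to subsequences freely. Call $\lambda_c$ *split* if $e_c=1$, and put $\mathcal D=\bigsqcup_{e_c>1}e_cH(\lambda_c)$. In $\mathcal H$ the number $1$ has multiplicity $s$, every multiplicity is at most $sk$, and every element is smaller than $2N$.

*Step 1: the split partitions have bounded Durfee squares.* They have $s$ corners in total. Cut a diagram into rectangular blocks along the horizontal and vertical lines through its corners. Hook lengths are constant along the antidiagonals of a block. A Durfee square of side $D$ contains a square of side at least $D/s$ inside one block, so $D\le s^2k$.

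For a partition with Frobenius coordinates $(a_i\mid b_i)$, reading off the hooks in, to the right of, and below the Durfee square gives
$$H(\lambda)=\sum_i[1,a_i]+\sum_i[1,b_i]+\{a_i+b_j+1\}_{i,j}-\{a_i-a_j\}_{i<j}-\{b_i-b_j\}_{i<j}.\tag{A.1}$$
By Step 1, the total number of arms $a_i$ and legs $b_i$ of split partitions is bounded. We may assume that each of them, divided by $N$, converges.

*Step 2: the split partitions are stacks of rectangles.* A prime $h\in\mathcal D$ equals some $e_c$, and so contributes at least $h$ to $n=O(N)$. Hence, for $x>0$, only boundedly many primes larger than $xN/2$ lie in $\mathcal D$. By the prime number theorem there are primes $h\sim xN$ that lie neither in $\mathcal D$ nor in the last three terms of (A.1). Compare multiplicities at such $h$. For each $i$, exactly $k$ of the arms and legs have limit $\mu_i$, and all others have limit $0$.

No partition has both an arm and a leg with positive limit, since it would have a hook longer than $2N$. After transposition, the positive limits therefore belong to arms. The corners of a partition correspond to its distinct row lengths, and the $s$ limits $\mu_i$ already require all $s$ corners. So the $k$ rows with limit $\mu_i$ lie in one partition and have a common length $m_i'$, and there are no other rows.

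*Step 3: each stack is a single rectangle.* The $s$ corner blocks have $k$ rows and more than $\varepsilon N$ columns. They contain each $h\le\varepsilon N$ with total multiplicity $s\min(h,k)$, which is its multiplicity in $\mathcal H$. Every $e_c>1$ belongs to $\mathcal D$, so it exceeds $\varepsilon N$. Consequently
$$|\mathcal D|\le n/(\varepsilon N)<k^2.$$
Suppose that two rectangles lie in one partition. Then (A.1) subtracts $k^2$ elements from the interval $(\varepsilon N,N/2)$. There the positive terms of (A.1), summed over the split partitions, have multiplicity exactly $sk$, as does $\mathcal H$. So these $k^2$ elements belong to $\mathcal D$, a contradiction.

*Step 4: the rectangles have full length.* The split partitions are now the $(m_i'^{\,k})$. Comparing multiplicities near $\mu_iN$ gives $j_i:=m_i-m_i'\ge0$ and
$$\mathcal D=\{\,m_i-l+u\mid i\in I,\ 0\le l<j_i,\ 0\le u<k\,\}.$$
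The $j_i$ are bounded by Step 3. Since $\mathcal D\subset(N,2N)$, every non-split partition is a single box. Write $w_i$ and $w_{ilu}$ for the numbers $w_c$ belonging to $(m_i'^{\,k})$ and to $m_i-l+u$. They are bounded, so we may take them and the $j_i$ constant. The equation for $n$ reads
$$\sum_i\Bigl(kw_i(m_i-j_i)+\sum_{l,u}w_{ilu}(m_i-l+u)\Bigr)=k\sum_iv_im_i.$$
Divide by $N$ and use the independence of the $\mu_i$. This gives $kw_i+\sum_{l,u}w_{ilu}=kv_i$ for each $i$, and hence
$$0=\sum_i\Bigl(\sum_{l,u}w_{ilu}(u-l)-kw_ij_i\Bigr)\ge\sum_ij_ik\Bigl(\frac{k-1}2-v_i\Bigr).$$
As $k>2v_i+1$, all $j_i$ vanish. Thus $\mathcal D$ is empty, $m_i'=m_i$ and $w_i=v_i$, contrary to our assumption. ∎

## References

[AKOV] Avni N., Klopsch B., Onn U., Voll C., Similarity classes of integral $\mathfrak p$-adic matrices and representation zeta functions of groups of type $A_2$, *Proc. Lond. Math. Soc.* **112** (2016).

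[BB] Belkale P., Brosnan P., Matroids, motives, and a conjecture of Kontsevich, *Duke Math. J.* **116** (2003).

[Du] Duflo M., Théorie de Mackey pour les groupes de Lie algébriques, *Acta Math.* **149** (1982).

[Gr] Green J.A., The characters of the finite general linear groups, *Trans. Amer. Math. Soc.* **80** (1955).

[Ha] Hadas I., Spectral equivalence of smooth group schemes over principal ideal local rings, 2022.

[HLR] Hausel T., Letellier E., Rodriguez-Villegas F., Locally free representations of quivers over commutative Frobenius algebras, *Selecta Math.* **30** (2024).

[HP] Halasi Z., Pálfy P.P., The number of conjugacy classes in pattern groups is not a polynomial function, *J. Group Theory* **14** (2011).

[Hr] Harnad J., Dual isomonodromic deformations and moment maps to loop algebras, *Comm. Math. Phys.* **166** (1994).

[Is] Isaacs I.M., *Character theory of finite groups*, Academic Press, 1976.

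[JP] Jambor S., Plesken W., Normal forms for matrices over uniserial rings of length two, *J. Algebra* **358** (2012).

[Ka] Kac V.G., Root systems, representations of quivers and invariant theory, *Lecture Notes in Math.* **996**, Springer, 1983.

[Kz] Kazhdan D., Proof of Springer's hypothesis, *Israel J. Math.* **28** (1977).

[Ma] Macdonald I.G., *Symmetric functions and Hall polynomials*, 2nd ed., Oxford, 1995.

[Mn] Mnëv N.E., The universality theorems on the classification problem of configuration varieties and convex polytopes varieties, *Lecture Notes in Math.* **1346**, Springer, 1988.

[On] Onn U., Representations of automorphism groups of finite $\mathfrak o$-modules of rank two, *Adv. Math.* **219** (2008).

[PSS] Prasad A., Singla P., Spallone S., Similarity of matrices over local rings of length two, *Indiana Univ. Math. J.* **64** (2015).

[Se] Serre J.-P., Quelques applications du théorème de densité de Chebotarev, *Publ. Math. IHÉS* **54** (1981).

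[Si] Singla P., On representations of general linear groups over principal ideal local rings of length two, *J. Algebra* **324** (2010).

[Ve] Vernet T., Positivity for toric Kac polynomials in higher depth, 2023.

[Y] Yamakawa D., Quiver varieties with multiplicities, Weyl groups of non-symmetric Kac–Moody algebras, and Painlevé equations, *SIGMA* **6** (2010), 087.
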